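# Green currents without algebraic stability, and their exceptional sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a dominant meromorphic self-map of a compact Kähler manifold with $\lambda_1^2>\lambda_2$. We prove that the normalized pull-backs of every smooth closed $(1,1)$-form converge to a multiple of a single Green current. No algebraic stability and no positivity of an invariant class are assumed. A positive closed current equidistributes if and only if its generic Lelong numbers vanish along an exceptional family of at most two subvarieties. We also prove a necessary and sufficient criterion whenever $\deg f^n=O(\lambda_1^n)$, and we show that the exceptional family is finite for endomorphisms and algebraically stable rational maps of $\mathbb P^k$.

## 1. Introduction

Let $(X,\omega)$ be a connected compact Kähler manifold of dimension $k$, with $dV=\omega^k$ of mass one. Let $f:X\dashrightarrow X$ be a dominant meromorphic map with indeterminacy set $I_f$. Put
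$$\deg_p(f^n)=\int (f^n)^*\omega^p\wedge\omega^{k-p},\qquad \lambda_p=\lim_n\deg_p(f^n)^{1/n},$$
with $\lambda_2=0$ if $k=1$. These limits exist [DS1], and $p\mapsto\lambda_p$ is log-concave. **We assume throughout that $\lambda:=\lambda_1>1$.** The map is *1-regular*, or algebraically stable, if $(f^n)^*=(f^*)^n$ on $H^{1,1}(X,\mathbb R)$.

A *current* will mean a difference of positive closed $(1,1)$-currents. By Siu's theorem it is uniquely the sum of a *divisorial* part $\sum a_j[F_j]$ and a *diffuse* part, which gives no mass to hypersurfaces. For $S\ge0$, we write $\nu(S,Z)$ for the generic Lelong number of $S$ along an irreducible subvariety $Z$.

### Previous results

The main theorem of Bayraktar [Ba2] assumes that $f$ is 1-regular, that $\lambda$ is a simple eigenvalue of $f^*$, and that the eigenclass $\alpha$ contains a positive current with zero Lelong numbers. It shows that $\lambda^{-n}(f^n)^*S$ tends to a Green current $T_\alpha$ when $S\in\alpha$ is smooth, or is positive with zero Lelong numbers everywhere. Its two aspects have been studied as follows.

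*Existence.* For 1-regular maps, Green currents were constructed on $\mathbb P^k$ by Sibony [Si], on surfaces with $\lambda_1^2>\lambda_2$ by Diller–Dujardin–Guedj [DDG], in nef eigenclasses by Diller–Guedj [DG], and in pseudoeffective eigenclasses under a further hypothesis in [Ba1]. Without stability, Diller–Roeder [DR] treated a class of toric surface maps. Nerrière [N] records the general problem as open. For plane maps of small topological degree he obtains convergence provided that no limit current charges a curve in any model. At the level of degrees, $\lambda_1^2>\lambda_2$ implies $\deg_1(f^n)\sim c\lambda^n$, by Boucksom–Favre–Jonsson [BFJ], Dang–Favre [DF] and Hu [H].

*Exceptional currents.* Complete criteria are known on $\mathbb P^1$ (Brolin, Lyubich, Freire–Lopes–Mañé), for endomorphisms of $\mathbb P^2$ (Favre–Jonsson [FJ]), and for special families such as Hénon maps. On $\mathbb P^k$, sufficient conditions are due to Guedj [G1], Dinh–Sibony [DS2] and Parra [Pa]. For endomorphisms, Parra shows that it suffices for the generic Lelong numbers to vanish along finitely many totally invariant subvarieties. He conjectures a necessary and sufficient condition of this form.

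### New results

Call a nonempty closed analytic set $Z\subsetneq X$ **attracting** if $\lambda^{-n}\log\operatorname{dist}(f^n(\cdot),Z)$ does not tend to $0$ in $L^1(X)$. Let $\mathcal E_f$ be the family of minimal attracting sets. A finite union of non-attracting sets is not attracting, so the members of $\mathcal E_f$ are irreducible. By Noetherianity, every attracting set contains one of them.

**Theorem A.** *Assume $\lambda_1^2>\lambda_2$.*

1. *There are a positive current $T$ of mass one and a linear form $c$ on $H^{1,1}(X,\mathbb R)$, positive on Kähler classes, such that*
$$\lambda^{-n}(f^n)^*\theta\to c(\theta)T$$
*for every smooth closed real $(1,1)$-form $\theta$. The current $f^*T-\lambda T$ is an effective $\mathbb R$-divisor, and it vanishes if $f$ is 1-regular.*
2. *The family $\mathcal E_f$ has at most two elements. A positive current $S$, in any class, satisfies $\lambda^{-n}(f^n)^*S\to c(S)T$ if and only if $\nu(S,Z)=0$ for all $Z\in\mathcal E_f$.*
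3. *There are positive divisorial currents $D_1,\dots,D_r$, with $0\le r\le2$, and additive functions $w_i\ge0$ on positive currents, such that every positive $S$ satisfies*
$$\lambda^{-2n}(f^{2n})^*S\to c(S)T+\sum_{i=1}^r w_i(S)(D_i-T).$$

The other two theorems allow $\lambda_1^2=\lambda_2$. They use the condition
$$\deg_1(f^n)=O(\lambda^n).\tag{G}$$

**Theorem B.** *Assume (G). Let $S$ be a positive current and $\theta$ a smooth form in its class. Then $\lambda^{-n}(f^n)^*(S-\theta)\to0$ if and only if $\nu(S,Z)=0$ for all $Z\in\mathcal E_f$.*

The hypotheses of [Ba2] imply (G), by Perron–Frobenius theory for the pseudoeffective cone. So Theorem B replaces the sufficient condition of [Ba2] by a necessary and sufficient one, in the full generality of that theorem.

**Theorem C.**

1. *If (G) holds and $I_f$ is not attracting, then $\mathcal E_f$ is finite and $f$ permutes it.*
2. *Both hypotheses hold if $f^*\{\omega\}=\lambda\{\omega\}$, in particular for all algebraically stable rational maps of $\mathbb P^k$.*
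3. *Suppose $f$ is holomorphic and $f^*\{\omega\}=\lambda\{\omega\}$. Consider the irreducible $Z\subsetneq X$ for which there are $s\ge1$ and $\delta>0$ with*
$$f^s(Z)=Z,\qquad \operatorname{ord}_Z\big((f^{sj})^*\mathcal I_Z\big)\ge\delta\lambda^{sj}\quad(j\ge1).\tag{1.1}$$
*Each of them satisfies $f^{-s}(Z)=Z$, and $\mathcal E_f$ consists of the minimal ones.*

For an endomorphism of $\mathbb P^k$, equidistribution is therefore *equivalent* to the vanishing of generic Lelong numbers along a finite, algebraically defined family of totally invariant subvarieties. This is a criterion of the kind sought in [Pa], in every dimension.

**Sharpness.** The map $z^{-2}\times\mathrm{id}$ on $\mathbb P^1\times Y$ exchanges two exceptional fibres, so the bound two and the even iterates in Theorem A are needed. The gap hypothesis is also needed. For the coordinate squaring map of $\mathbb P^k$, all $k+1$ coordinate points lie in $\mathcal E_f$. For the monomial surface map given by multiplication by $1+2i$ on $\mathbb Z[i]$, the sequence $\lambda^{-n}\deg_1(f^n)$ does not converge.

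**What is not proved.** We show that either $T$ is diffuse, or $T$ is divisorial and $\mathcal E_f=\emptyset$. We do not exclude the second case, so [N, Question 1.2] is not settled, although convergence no longer depends on it. We also do not prove that $\mathcal E_f$ is finite under (G) alone.

**Sources of the methods.** Working on all models of $X$ follows [BFJ, DF, DR, N]. Lemma 2.1 reformulates the volume estimates of [G2, Ba2]. Parra [Pa] used Demailly approximation in this problem. Siu's bigness criterion has been applied to degree growth by Dang and by Xie. Lemma 6.2 is a special case of the triple-point theorems of Eremenko–Fuglede–Sodin and Tsirelson, proved here by a blow-up argument in the spirit of Tolsa–Volberg. Section 7 is related to work of Favre, Dinh and Gignac on cocycles and recurrence in the Zariski topology.

## 2. Preliminaries

We normalize $dd^c\log|z|=\delta_0$ and write qpsh for quasi-plurisubharmonic. See [De2] for the standard theorems of Siu, Skoda, Hörmander and Ohsawa–Takegoshi, and for the coherent multiplier ideals $\mathcal J(\varphi)$. Near a point $x$, with $g$ holomorphic, Skoda's estimates read
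$$\nu(\varphi,x)<1\Rightarrow e^{-2\varphi}\in L^1,\qquad |g|^2e^{-2\varphi}\in L^1\Rightarrow\nu(\varphi,x)<k+\operatorname{ord}_xg.\tag{2.1}$$

### Currents on models

A *model* is a bimeromorphic morphism $Y\to X$ from a compact Kähler manifold. A *Cartier current* is a current on a model, identified with its pull-backs to higher models. Cartier classes are defined in the same way. A positive Cartier current whose class is defined on $Y$ is itself defined on $Y$, because psh functions extend across codimension two. We call a Cartier current *bounded* if it has locally bounded potentials on some model.

Write $S_X$ for the push-forward of $S$ to $X$, and put $\deg S=\int S_X\wedge\omega^{k-1}$. By resolution of indeterminacies, pull-back by $f$ acts functorially on Cartier currents. Let $L$ be this operator divided by $\lambda$. For a current $S$ on $X$,
$$(L^nS)_X=\lambda^{-n}(f^n)^*S.$$

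For classes, write $\alpha\preceq\beta$ if $\beta-\alpha$ contains a positive Cartier current. Since $\omega$ is big on every model,
$$\|\alpha\|=\inf\{t>0:-t\omega\preceq\alpha\preceq t\omega\}$$
is finite. Applied to currents, $\preceq$ and $\|\cdot\|$ refer to their classes. Put $e_n=\deg L^n\omega=\lambda^{-n}\deg_1(f^n)$. Then
$$|\deg L^n\alpha|\le e_n\|\alpha\|.\tag{2.2}$$
The critical divisor $\operatorname{Crit}(f^n)$ has class $K_X-(f^n)^*K_X$. Under (G) its degree is therefore $O(\lambda^n)$.

### Functions

Let $\mathcal D$ be the space of differences of qpsh functions, defined almost everywhere. It is a vector lattice, it is the same on all models, and it is stable under $Lu:=\lambda^{-1}u\circ f$. We have $L\,dd^cu=dd^cLu$. For measurable $u$ put
$$\|u\|_e=\inf\Big\{t>0:\int e^{|u|/t}dV\le2\Big\},\qquad [u]=\inf\{t>0:e^{|u|/t}\in L^1\}.$$
Note that $\|u\|_{L^1}\le\|u\|_e$. If $dd^cu=S-S'$ on $X$ with $S,S'\ge0$, the uniform form of Skoda's theorem gives
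$$\Big\|u-\int u\,dV\Big\|_e\le C\deg S.\tag{2.3}$$
Such functions, with $\int u\,dV$ and $\deg S$ bounded, form a compact subset of $L^1$.

**Lemma 2.1.** *Assume (G). There is $M$ such that all measurable $u$ satisfy*
$$\|L^nu\|_e\le M\|u\|_e\quad(n\ge0),\qquad \limsup_n\|L^nu\|_e\le M[u].$$

*Proof.* Let $\tau$ be the topological degree, and write $(f^n)^*dV=e^{J_n}dV$. Then $J_n=\sum_{j<n}J_1\circ f^j$. Resolving $f$ shows that $J_1\in\mathcal D$.

Suppose $\|u\|_e\le1$. By change of variables, $\int e^{|u|\circ f^n+J_n}dV\le2\tau^n$. Hence $r_n=(|u|\circ f^n+J_n-n\log\tau)_+$ satisfies $\int e^{r_n}dV\le3$, and so $\|r_n\|_e\le2$. Therefore
$$\|u\circ f^n\|_e\le\big(C(n+1)+\|J_n\|_e\big)\|u\|_e.\tag{2.4}$$
In particular, composition with $f$ is a bounded operator.

Put $b_j=\int J_1\circ f^j\,dV$. By (2.2) and (2.3), $\|J_1\circ f^j-b_j\|_e\le C\lambda^j$. Composing once with $f$ and integrating gives $|b_{j+1}-b_j|\le C\lambda^j$. Thus $\|J_n\|_e\le C\lambda^n$, and (2.4) gives the first assertion.

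If $t>[u]$, then $\|u1_{\{|u|>s\}}\|_e\le t$ for large $s$. Since $L^n(u1_{\{|u|\le s\}})\to0$ uniformly, the second assertion follows. ∎

Under (G), the sequence $(L^nu)$ is thus relatively compact in $L^1$ for $u\in\mathcal D$, with limit points in $\mathcal D$. Moreover, $L$ preserves convergence in measure, so it is $L^1$-continuous on $\|\cdot\|_e$-bounded sets.

**Lemma 2.2.** *(a) Assume (G). If $u\in\mathcal D$ and all limit points of $(L^nu)$ are constant, then $L^nu\to0$ in $L^1$.*

*(b) If $0\le h\in\mathcal D$, then the divisorial part of $dd^ch$ is $\le0$. If the diffuse part is also $\le0$, then $h$ is constant.*

*Proof.* (a) The compact set $K$ of limit points satisfies $K=LK=\lambda^{-1}K$, so $K=\{0\}$.

(b) Write $h=\varphi-\varphi'$ with $\varphi\ge\varphi'$ qpsh. Then $\nu(\varphi,\cdot)\le\nu(\varphi',\cdot)$, which is the first claim. The second follows from the maximum principle. ∎

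We need Demailly's approximation [De1] with a parameter that is uniform in a fixed class.

**Lemma 2.3.** *Let $\theta$ be a smooth closed $(1,1)$-form on a model $Y$, and let $\varepsilon>0$. There are an integer $q\ge1$ and a Kähler form $\kappa$ on $Y$, with $\|\kappa\|\le\varepsilon$, such that every positive $S\in\{\theta\}$ satisfies an identity of Cartier currents*
$$S+\kappa+dd^cu=[D]+P.$$
*Here $P$ is positive and bounded, $qD$ is an effective integral divisor on a model, $[D]\le S$, and $e^{|u|/\varepsilon}\in L^1(dV)$.*

*Proof.* Write $S=\theta+dd^c\varphi$. Fix coordinate balls $U_i''\Subset U_i'\Subset U_i$, with the $U_i''$ covering $Y$ and $\theta=dd^c\rho_i$ on $U_i$. Let $B_i$ be the Bergman function of $U_i$ for the weight $e^{-2q(\rho_i+\varphi)}$, and put $\psi_i=\frac1{2q}\log B_i-\rho_i$.

The differences $\rho_i-\rho_j$ are pluriharmonic. Localization of Bergman kernels by Hörmander's estimate therefore gives $\psi_i\le\psi_j+C/q$ on $U_i'\cap U_j'$, with $C$ independent of $q$ and $\varphi$. Fix smooth functions $\chi_i$ that vanish on $U_i''$ and are $<-C$ near $\partial U_i'$. Then
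$$\varphi_q(x)=\max_{U_i'\ni x}\big(\psi_i(x)+\chi_i(x)/q\big)$$
is $(\theta+\kappa)$-psh, where $\kappa$ is $1/q$ times a fixed Kähler form.

By Ohsawa–Takegoshi, $\varphi\le\varphi_q+O(1)$. Locally $\varphi_q=\frac1{2q}\log\sum|g_l|^2+O(1)$, where the $g_l$ generate $\mathcal J(q\varphi)$. So $u=\varphi_q-\varphi$ is bounded below and $e^{2qu}$ is integrable. Take $q$ large, and pass to a model on which $\mathcal J(q\varphi)$ becomes $\mathcal O(-qD)$. ∎

The class of $P$ is nef, since $P$ is positive with bounded potentials [De1].

## 3. Proof of Theorem B

Assume (G). For a closed analytic set $Z\subsetneq X$, fix a qpsh function $\varphi_Z\le0$ that is locally $\log\sum|g_l|+O(1)$, where the $g_l$ generate $\mathcal I_Z$. Put $\varphi_\emptyset=0$. By the Łojasiewicz inequality, $Z$ is attracting if and only if $L^n\varphi_Z\not\to0$.

**Lemma 3.1.** *Let $\varphi$ be qpsh and $\delta>0$. If $E=\{x:\nu(\varphi,x)\ge\delta\}$ is not attracting, then $\limsup\|L^n\varphi\|_{L^1}\le M\delta$.*

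*Proof.* We may assume $\varphi\le0$. By (2.1) and the Nullstellensatz, $\mathcal J(\varphi/\delta)\supset\mathcal I_E^s$ for some $s$. Hence $v=(s\delta\varphi_E-\varphi)_+$ satisfies $[v]\le\delta/2$. Now apply Lemma 2.1 and the inequality $|\varphi|\le v+s\delta|\varphi_E|$. ∎

Write $S=\theta+dd^c\varphi$. By Lemma 2.2(a), $\lambda^{-n}(f^n)^*(S-\theta)\to0$ if and only if $L^n\varphi\to0$.

If $L^n\varphi\not\to0$, Lemma 3.1 shows that $\{\nu(\varphi,\cdot)\ge\delta\}$ is attracting for some $\delta>0$. This set contains some $Z\in\mathcal E_f$, and $\nu(S,Z)>0$.

Conversely, suppose $\nu(S,Z)>0$ for some $Z\in\mathcal E_f$. By (2.1), $\mathcal J(q\varphi)\subset\mathcal I_Z$ for large $q$. Thus $\varphi\le\varphi_q+O(1)\le\varphi_Z/q+O(1)$, and so $L^n\varphi\not\to0$. ∎

## 4. Strong convergence of classes

In Sections 4–6 we assume $\lambda_1^2>\lambda_2$. We use Popovici's Kähler version of Siu's criterion [Po]:

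> If $A,B$ are nef classes on a compact Kähler $k$-fold and $A^k>kA^{k-1}B$, then $A-B$ is big.

For a nef Cartier class $\gamma$, put $\sigma(\gamma)=\max_{2\le p\le k}\gamma^p\omega^{k-p}$, with $\sigma=0$ if $k=1$.

**Lemma 4.1.** *Let $\alpha,\beta,\gamma$ be nef Cartier classes with $\alpha,\beta\preceq\gamma$ and $\deg\alpha=\deg\beta$. If $\sigma(\gamma)\le\eta$ and $0<\eta\le1$, then $\|\alpha-\beta\|\le C_k\eta^{1/k}$.*

*Proof.* Intersection numbers of nef classes are monotone for $\preceq$. Hence $\alpha^j\beta\,\omega^{k-1-j}\le\eta$ for $j\ge1$. For $A=\alpha+t\omega$ this gives
$$A^k-kA^{k-1}\beta\ge t^k+kt^{k-1}(\deg\alpha-\deg\beta)-k\eta(1+t)^{k-1}.$$
The middle term vanishes. Choose $C_k$ with $C_k^k>k(1+C_k)^{k-1}$, and put $t=C_k\eta^{1/k}$. The right side is then positive, so $\beta\preceq\alpha+t\omega$. The same holds with $\alpha$ and $\beta$ exchanged. ∎

Put $H_n=L^n\omega/e_n$ and $T_n=(H_n)_X$. Both have degree one. Log-concavity gives $\lambda_p<\lambda^p$ for $p\ge2$, so $\sigma(H_n)=O(\rho^{kn})$ for some $\rho<1$.

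**Proposition 4.2.** *The sequence $(H_n)$ is Cauchy for $\|\cdot\|$. For every Cartier class $\alpha$, the limit $c(\alpha)=\lim\deg L^n\alpha$ exists, and*
$$\|L^n\alpha-c(\alpha)H_n\|\to0.$$
*The form $c$ is positive on nef and big classes. In particular, (G) holds.*

*Proof.* Let $\beta$ be nef and big, so that $A^{-1}\omega\preceq\beta\preceq A\omega$ for some $A\ge1$. Then $\beta_n=L^n\beta/\deg L^n\beta\preceq A^2H_n$. Lemma 4.1 gives
$$\|\beta_n-H_n\|=O(\rho^n).\tag{4.1}$$
Taking $\beta=L\omega$, we get $\|H_{n+1}-H_n\|=O(\rho^n)$. By (2.2), the ratios $e_{n+1}/e_n=\deg LH_n$ converge at rate $O(\rho^n)$. Their limit is $1$, since $e_n^{1/n}\to1$.

For general nef and big $\beta$, (4.1) now gives
$$\frac{\deg L^{n+1}\beta}{\deg L^n\beta}=\deg L\beta_n=1+O(\rho^n).$$
So $\deg L^n\beta$ has a finite positive limit, and the assertions hold for $\beta$. Every Cartier class is a difference of two Kähler classes on a model, which finishes the proof. ∎

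It follows that $c\circ L=c$, that $|c(\alpha)|\le C\|\alpha\|$, and that $c(H_n)=c(\omega)/e_n\to1$.

## 5. The Green current

For a Cartier current $S$, let $|S|$ be the norm of $S_X$ in the dual of the $C^2$ forms. Consider the seminorm $N(S)=\limsup_n|L^nS|$. By (2.2) and Lemma 2.1,
$$N(LS)=N(S),\qquad N(R)\le C\|R\|\ \text{ for }R\ge0,\qquad N(dd^cu)\le C[u].\tag{5.1}$$

**Lemma 5.1.** *If $P$ is a bounded Cartier current, then $|(L^nP)_X-c(P)T_n|\to0$. Moreover, $T_{n+1}-T_n\to0$.*

*Proof.* We first show that $N(P)\le C\|P\|$. Let $\varepsilon>\|P\|$, and choose positive Cartier currents
$$R^\pm=\varepsilon\omega\pm P+dd^cu^\pm.$$
Since $P$ is bounded, both $u^\pm$ are bounded above, and we may assume $u^\pm\le0$. Their sum is $2\varepsilon\omega$-psh on $X$. By (2.3),
$$[u^+]\le[u^++u^-]\le C\varepsilon.$$
As $\|R^+\|\le2\varepsilon$, (5.1) gives $N(P)\le C\varepsilon$.

If $c(P)=0$, we deduce that $N(P)=N(L^mP)\le C\|L^mP\|\to0$. Apply this to $P-c(P)\omega/c(\omega)$ for a general bounded $P$, and to $L\omega-\omega$. Both assertions follow, because $e_n\to c(\omega)$. ∎

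Call a positive current $R$ on $X$ *invariant* if $f^*R=\lambda R$ on a dense Zariski open set. The diffuse part of an invariant current is invariant, since $f$ is a local biholomorphism on a dense Zariski open set $U$.

Each $T_n$ is a form with $L^1$ coefficients. Hence $f^*T_n-\lambda(e_{n+1}/e_n)T_{n+1}$ is an effective $\mathbb R$-divisor supported in $X\setminus U$. If $f$ is 1-regular, its class is zero, so it vanishes. By Lemma 5.1 and the continuity of $f^*$ on positive currents, the same statements hold for $f^*T'-\lambda T'$, where $T'$ is any limit point of $(T_n)$. In particular, every limit point is invariant.

**Lemma 5.2.** *If $R\ne0$ is a diffuse invariant positive current, then $T_n\to R/\deg R$.*

*Proof.* Apply Lemma 2.3 on $X$ to get $R+\kappa+dd^cu=[D]+P$. Put
$$Q=R-[D]=P-\kappa-dd^cu.$$
Then $0\le Q\le R$ as Cartier currents. The current $(L^nQ)_X$ agrees with $R$ on a dense Zariski open set. Hence $(L^nQ)_X=R+\Delta_n$, where $\Delta_n$ is an effective $\mathbb R$-divisor.

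Let $F$ be a component of $\Delta_n$, with coefficient $a>0$. Let $j$ be its multiplicity in $\operatorname{Crit}(f^n)$. We have $j\ge1$, because $R$ is diffuse. Near a general point of $F$, choose coordinates with $F=\{z_1=0\}$. There $-u\circ f^n$ is a potential of $\lambda^nL^nQ$ up to a bounded function, so
$$u\circ f^n\ge-\lambda^na\log|z_1|-O(1).$$
On the other hand, $\int e^{u\circ f^n/\varepsilon}(f^n)^*dV<\infty$ by change of variables. This forces $\lambda^na/\varepsilon<2j+2\le4j$. Therefore
$$\deg\Delta_n\le4\varepsilon\lambda^{-n}\deg\operatorname{Crit}(f^n)\le C\varepsilon.$$

By (5.1) and Lemma 5.1, we obtain $\limsup|R-c(P)T_n|\le C\varepsilon$. Taking degrees gives $|\deg R-c(P)|\le C\varepsilon$. Thus $\limsup|R-(\deg R)T_n|\le C\varepsilon$, and $\varepsilon$ is arbitrary. ∎

**Proposition 5.3.** *The sequence $(T_n)$ converges. Its limit $T$ is either diffuse or divisorial.*

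*Proof.* If there is a nonzero diffuse invariant positive current, Lemma 5.2 applies. Otherwise every invariant positive current is divisorial. In that case, let $T'=\lim T_{n_j}$ and $T''=\lim T_{m_j}$ be two limit points. By Proposition 4.2 we can write
$$H_{n_j}-H_{m_j}+\varepsilon_j\omega=R_j+dd^ch_j,\tag{5.2}$$
with $\varepsilon_j\to0$, $R_j\ge0$, $\|R_j\|\le2\varepsilon_j$ and $\int h_j\,dV=0$.

By (2.3), the $h_j$ are bounded for $\|\cdot\|_e$. After extraction they converge in $L^1$ to some $h\in\mathcal D$, with $dd^ch=T'-T''$. Applying $L$ to (5.2) and using $T_{n+1}-T_n\to0$, we also get $dd^cLh=T'-T''$. So $Lh-h$ is constant. After adding a constant to $h$, we have $Lh=h$.

The current $T''+dd^c\max(h,0)$ is positive, since its potential is the maximum of potentials of $T'$ and $T''$. It is invariant, hence divisorial. By Lemma 2.2(b), $\max(h,0)$ is constant. It is fixed by $L$, so it is zero. In the same way $\max(-h,0)=0$. Thus $T'=T''$. ∎

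Lemma 5.1, the discussion following it, and Proposition 5.3 prove Theorem A(1). Theorem B then gives the equivalence in A(2).

## 6. At most two exceptional subvarieties

Suppose first that $T$ is divisorial. Let $\varphi\le0$ be qpsh and let $u$ be a limit point of $(L^n\varphi)$. Then $dd^c(-u)\le CT$, so Lemma 2.2 gives $L^n\varphi\to0$. Hence $\mathcal E_f=\emptyset$, and Theorem A holds with $r=0$.

For the rest of this section, assume that $T$ is diffuse.

**Proposition 6.1.** *For every positive Cartier current $S$ there is $b(S)\ge0$ such that every limit point of $(L^nS)_X$ has diffuse part $b(S)T$.*

*Proof.* Let $S'$ and $S''$ be limit points, and let $b$ be the degree of the diffuse part of $S'$. It suffices to prove $S''\ge bT$. Indeed, taking $S''=S'$ then identifies the diffuse part of $S'$ as $bT$, and exchanging $S'$ and $S''$ shows that $b$ does not depend on $S'$.

Put $c=c(S)=\deg S'$, and let $\varepsilon>0$ be small. Choose $\ell$ such that
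$$\sigma(H_\ell)\le\varepsilon,\qquad |c(H_\ell)-1|\le\varepsilon,\qquad \|L^nS-cH_\ell\|<\varepsilon\quad(n\ge\ell).$$
Let $Y$ be a model on which $\theta=cH_\ell+\varepsilon\omega$ is smooth. For $n\ge\ell$, choose a Cartier current $R_n\ge0$ with $L^nS+R_n\in\{\theta\}$. Then $\|R_n\|\le2\varepsilon$. The currents $L^nS+R_n$ are all defined on the fixed model $Y$. Lemma 2.3 gives
$$L^nS+R_n+\kappa+dd^cu_n=[D_n]+P_n,\tag{6.1}$$
with $q$ and $\kappa$ independent of $n$.

Pass to a subsequence along which $(L^nS)_X\to S'$, $(R_n)_X\to R'$ and $[D_n]_X\to D'$. A limit of effective integral divisors is an integral divisor, so $D'$ is divisorial. Since $D'\le S'+R'$, we get $\deg D'\le c-b+\deg R'$. Taking degrees in (6.1), we can therefore fix $n$ with
$$t:=\deg P_n\ge b-\varepsilon.$$

By (6.1), $P_n\preceq cH_\ell+2\varepsilon\omega$. Thus both $P_n$ and $tH_\ell$ are $\preceq\gamma:=(c+2)H_\ell+2\varepsilon\omega$, and $\sigma(\gamma)\le C\varepsilon$. Lemma 4.1 gives $\|P_n-tH_\ell\|\le C\varepsilon^{1/k}$. Hence
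$$c(P_n)\ge b-C\varepsilon^{1/k}.$$

Now apply $L^m$ to (6.1), discard the positive term $L^m[D_n]$, and let $m\to\infty$ so that $(L^{n+m}S)_X\to S''$. By (5.1) and Lemma 5.1, every smooth positive $(k-1,k-1)$-form $\Phi$ satisfies
$$\langle S'',\Phi\rangle\ge c(P_n)\langle T,\Phi\rangle-C\varepsilon\|\Phi\|_{C^2}.$$
Letting $\varepsilon\to0$ gives $S''\ge bT$. ∎

Consequently, for each $u\in\mathcal D$ there is a number $a(u)$ such that $dd^cu_\infty$ has diffuse part $a(u)T$ for every limit point $u_\infty$ of $(L^nu)$. Clearly $a(Lu)=a(u)$. Lemma 2.2 gives
$$u\ge0\ \text{ and }\ a(u)\le0\quad\Longrightarrow\quad L^nu\to0.\tag{6.2}$$

Call two functions *disjoint* if their product vanishes almost everywhere.

**Lemma 6.2.** *Let $h_1,h_2,h_3\ge0$ be pairwise disjoint, locally integrable functions on an open subset of $\mathbb R^d$. Suppose $\Delta h_i=\mu-\nu_i$, where $\mu$ and the $\nu_i$ are positive Radon measures and each $\nu_i$ is singular with respect to $\mu$. Then $\mu=0$.*

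*Proof.* Suppose $\mu\ne0$. By the Besicovitch differentiation theorem, there is a point $x$ such that the balls $B_r=B(x,r)$ satisfy, as $r\to0$,
$$\nu_i(B_r)/\mu(B_r)\to0,\qquad \liminf r^{-d}\mu(B_r)>0.$$
The second property gives radii $r_j\to0$ with $\mu(B_{2r_j})\le2^{d+1}\mu(B_{r_j})$. On $\{|y|<2\}$ put
$$g_{i,j}(y)=r_j^{d-2}\,h_i(x+r_jy)/\mu(B_{r_j}).$$
The measures $\Delta g_{i,j}$ have bounded total variation. After extraction they converge to a nonzero measure $\tilde\mu$, which is the same for all $i$.

Write $g_{i,j}$ as the Newton potential of its Laplacian plus a harmonic function. The potentials are relatively compact in $L^1$. Since $g_{i,j}\ge0$, the harmonic parts are locally uniformly bounded below. By Harnack's inequality, after extraction each sequence $(g_{i,j})_j$ either converges in $L^1_{loc}$ or tends to $+\infty$ in measure.

If one sequence tended to $+\infty$, the others would tend to $0$ by disjointness, which would give $\tilde\mu=0$. So all three converge. The limits $g_i$ are pairwise disjoint and satisfy $\Delta g_i=\tilde\mu$, so none of them is zero. The function $g_1-g_2$ is harmonic and vanishes on $\{g_3>0\}$, which has positive measure. Hence $g_1=g_2$, contradicting disjointness. ∎

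**End of the proof of Theorem A.** Fix a nonprincipal ultrafilter on the even positive integers. For $u\in\mathcal D$, let $\Pi u$ be the $L^1$-limit of $L^nu$ along it. The map $\Pi$ is linear, and it commutes with $L$ and with absolute values. So $V=\Pi\mathcal D$ is an $L$-invariant vector sublattice of $\mathcal D$.

A nonzero $h\ge0$ in $V$ equals $\Pi u$ for some $u\ge0$, and $a(u)>0$ by (6.2). By Lemma 2.2(b), after rescaling $h$ we have
$$dd^ch=T-D,\qquad D\ge0\text{ divisorial}.\tag{6.3}$$
Apply Lemma 6.2 in a chart where $T\ne0$. It shows that $V$ does not contain three nonzero, pairwise disjoint elements.

Choose a pairwise disjoint family $h_1,\dots,h_r$ of nonzero nonnegative elements of $V$, of maximal size $r\le2$, normalized so that $dd^ch_i=T-D_i$. We claim that it is a basis. Let $g\in V$ and $t\in\mathbb R$. By maximality, one of the two functions $\min(h_i,(g-th_i)_\pm)$ vanishes. As $t$ is arbitrary, $g/h_i$ equals a constant $t_i$ on $\{h_i>0\}$. Then $|g-\sum t_ih_i|$ is disjoint from every $h_i$, so it is zero.

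The functions $Lh_i$ are again nonzero, nonnegative and disjoint. They also satisfy (6.3), because $a\circ L=a$. So $L$ permutes the $h_i$. Therefore $L^2$, and hence $\Pi$, is the identity on $V$.

For $u\in\mathcal D$, the function $g=|u-\Pi u|$ now satisfies $\Pi g=0$, so $a(g)=0$. By (6.2),
$$L^n(u-\Pi u)\to0,\qquad\text{and hence}\qquad L^{2n}u\to\Pi u.\tag{6.4}$$
For $S=\theta+dd^c\varphi\ge0$, write $\Pi\varphi=-\sum w_i(S)h_i$. Since $\Pi$ kills bounded functions, the $w_i$ are well defined, additive and nonnegative. Applying $dd^c$ to (6.4) proves A(3).

Finally, let $Z\ne Z'$ belong to $\mathcal E_f$. The function $\max(\varphi_Z,\varphi_{Z'})$ has positive Lelong numbers only on $Z\cap Z'$, which is not attracting. By Lemma 3.1, $\max(\Pi\varphi_Z,\Pi\varphi_{Z'})=0$. The functions $-\Pi\varphi_Z$, for $Z\in\mathcal E_f$, are thus pairwise disjoint, and they are nonzero by (6.4). Hence $\#\mathcal E_f\le r\le2$. ∎

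## 7. Proof of Theorem C

For a closed analytic set $A$, define the closed analytic sets
$$f(A)=\overline{f(A\setminus I_f)},\qquad f^{-1}A=I_f\cup\{x\notin I_f:f(x)\in A\}.$$
We iterate these operations, and put $I_m=f^{-m}\emptyset$.

### Part (1)

Assume (G), and assume that $I_f$ is not attracting. For $A\ne X$, the Nullstellensatz on a resolution of $f$ gives
$$|\varphi_{f^{-1}A}|\le C\big(1+|\varphi_A\circ f|+|\varphi_{I_f}|\big).$$
So if $A$ is not attracting, neither is $f^{-m}A$. In particular, $I_m$ is not attracting.

**Lemma 7.1.** *For each $Z\in\mathcal E_f$ there is $\delta>0$ with the following property. For every $m\ge1$ there is $Z'\in\mathcal E_f$ with $f^m(Z')=Z$ and*
$$\nu(\varphi_Z\circ f^m,x)\ge\delta\lambda^m\qquad(x\in Z'\setminus I_m).$$

*Proof.* Put $\eta=\limsup\|L^n\varphi_Z\|_{L^1}>0$ and $\delta=\eta/2M$. Choose $C$ with $dd^c\varphi_Z\ge-C\omega$, and let $g$ be a qpsh potential of $C(L^m\omega)_X$. Since $g$ is smooth off $I_m$, Lemma 3.1 gives $L^ng\to0$.

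The function $\psi=L^m\varphi_Z+g$ is qpsh, and $\limsup_n\|L^n\psi\|_{L^1}=\eta$. By Lemma 3.1, the set $\{\nu(\psi,\cdot)\ge\delta\}$ is attracting, so it contains some $Z'\in\mathcal E_f$. We have $Z'\not\subset I_m$, and the stated inequality holds. It implies $f^m(Z')\subset Z$. Since $Z'\subset f^{-m}(f^m(Z'))$, the set $f^m(Z')$ is attracting. By minimality it equals $Z$. ∎

An *orbit of length $m$* is a sequence $x_m\mapsto\dots\mapsto x_0$ with $x_1,\dots,x_m\notin I_f$. Call it *$Z$-good* if
$$\nu(\varphi_Z\circ f^j,x_j)\ge\delta_Z\lambda^j\qquad(0\le j\le m).$$
The constant $\delta_Z>0$ is chosen as follows. For $x\notin I_l$ and $\psi$ qpsh near $f^l(x)$, (2.1) and change of variables give
$$\nu(\psi\circ f^l,x)\le\big(k+\operatorname{ord}_x\operatorname{Crit}(f^l)\big)\,\nu(\psi,f^l(x))\le C\lambda^l\,\nu(\psi,f^l(x)).$$
With $\delta_Z=\delta/C$, every orbit of length $m$ starting in the set $Z'\setminus I_m$ of Lemma 7.1 is therefore $Z$-good.

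**Lemma 7.2.** *Let $B$ be a closed analytic set and $\varepsilon>0$. There are $\varepsilon'>0$ and a closed analytic set $B^*$, contained in a finite union of sets $f^i(B)$ with $i\ge0$, such that $f(B^*)\subset B^*$ and the following holds. For large $m$, every orbit of length $m$ that visits $B$ at least $\varepsilon m$ times visits $B^*$ at least $\varepsilon'm$ times.*

*Proof.* Use Noetherian induction on $B$, the empty case being trivial. If $B$ has $s\ge2$ components, apply the induction hypothesis to each of them with $\varepsilon/s$.

Let $B$ be irreducible, and put $l=\lceil2/\varepsilon\rceil$. For $1\le i\le l$, let $B_i$ be the closure of $(B\cap f^{-i}B)\setminus I_i$. At least $\varepsilon m/2-1$ visits to $B$ are followed by another within $l$ steps, and these lie in $\bigcup B_i$. If $\bigcup B_i\ne B$, apply the induction hypothesis to this union. Otherwise $f^i(B)\subset B$ for some $i$, and we take $B^*=B\cup\dots\cup f^{i-1}(B)$. ∎

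Let $W$ be a closed analytic set with $f(W)\subset W$. Define $\mathcal E(W)$ to be the set of $Z\in\mathcal E_f$ such that, for every $m$, the endpoints of $Z$-good orbits of length $m$ in $W$ are Zariski dense in $Z$. Each such $Z$ is contained in $W$, and Lemma 7.1 gives $\mathcal E(X)=\mathcal E_f$. We prove by Noetherian induction that $\mathcal E(W)$ is finite.

If $f(W)\ne W$, then $\mathcal E(W)\subset\mathcal E(f(W))$ and we are done. So assume $f(W)=W\ne\emptyset$. Then $f$ permutes the components of $W$ by generically finite maps. Choose a nowhere dense analytic set $B\subset W$ outside which $f$ is a local biholomorphism between smooth parts of $W$.

Give $W$ the sum of the volume measures of its components, and put
$$\tau_W(\psi,x)=\inf\{t>0:e^{-\psi/t}\text{ is integrable on }W\text{ near }x\}.$$
Let $e^J$ be the real Jacobian of $f|_W$. Resolving $W$ and $f|_W$ shows that $e^{-sJ}$ is integrable for some $s>0$. With $p=s/(1+s)$, we have
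$$e^{-p\,\psi\circ f/t}=\big(e^{-\psi\circ f/t+J}\big)^p\big(e^{-sJ}\big)^{1-p}.$$
Put $K=1/p$. Hölder's inequality and change of variables give
$$\tau_W(\psi\circ f,x)\le K\,\tau_W(\psi,f(x))\qquad(x\in W\setminus I_f).$$
If $x\notin B$, the same inequality holds with $1$ in place of $K$.

Let $Z\in\mathcal E(W)$, and suppose that $Z$ is not a component of $W$. Then $\tau_W(\varphi_Z,\cdot)\le C_Z$ on $W$. Orbits in $W$ ending in $Z$ avoid the isolated points of $W$. At any other point, Lelong's lower bound for the volume of $W$ in small balls gives $\tau_W(\psi,x)\ge\nu(\psi,x)/2k$. Hence a $Z$-good orbit of length $m$ in $W$ satisfies
$$\frac{\delta_Z\lambda^m}{2k}\le C_Z\,K^{\#\{j\,:\,x_j\in B\}}.$$
For large $m$ it therefore visits $B$ at least $\varepsilon m$ times, where $\varepsilon=\log\lambda/(2\log K)$ does not depend on $Z$.

Apply Lemma 7.2. We have $B^*\subset W$ and $\dim B^*<\dim W$. Since $B^*$ is forward invariant, a final segment of the orbit, of length at least $\varepsilon'm-1$, lies in $B^*$. Thus $Z\in\mathcal E(B^*)$. So $\mathcal E(W)$ is contained in the union of $\mathcal E(B^*)$ and the set of components of $W$, which completes the induction.

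Hence $\mathcal E_f$ is finite. By Lemma 7.1, each member is the image of a member, so $f$ permutes $\mathcal E_f$.

### Part (2)

Write $(L\omega)_X=\omega+dd^c\gamma$ with $\gamma\le0$ qpsh. On a resolution $\pi:Y\to X$ of $f$,
$$\omega+dd^c\gamma=L\omega+[E],$$
where $E$ is an effective exceptional $\mathbb R$-divisor. So $L\omega\preceq\omega$, and (G) holds.

By induction, $g_n=\sum_{j<n}L^j\gamma$ is $\omega$-psh. Since $g_{n+1}=\gamma+Lg_n$, (2.3) and Lemma 2.1 give
$$\int g_{n+1}\,dV=\lambda^{-1}\int g_n\,dV+O(1).$$
These integrals are therefore bounded. As $\gamma\le0$, it follows that $L^n\gamma\to0$ in $L^1$.

Let $x\in I_f$. If $E$ missed the compact connected fibre $\pi^{-1}(x)$, then $(f\circ\pi)^*\omega$ would have a smooth psh potential near that fibre. The map $f\circ\pi$ would then be constant on the fibre, contradicting $x\in I_f$. So $E$ meets the fibre, and $e^{-t\gamma}$ is not integrable near $x$ for large $t$. By (2.1), $\nu(\gamma,x)>0$. Theorem B now shows that $I_f$ contains no member of $\mathcal E_f$, so it is not attracting.

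### Part (3)

Here $f$ is finite and open, of degree $\lambda^k$. The function $\gamma$ is smooth, so $g_n$ converges uniformly, and $T=\lim L^n\omega$ has continuous potentials.

Let $s$ be the order of the permutation of $\mathcal E_f$. In Lemma 7.1 with $m=sj$ we must have $Z'=Z$. So every member of $\mathcal E_f$ satisfies (1.1).

Conversely, let $Z$ satisfy (1.1), and take $S=C\omega+dd^c\varphi_Z\ge0$. Then $\nu(L^{sj}S,Z)\ge\delta$ for all $j$. By upper semicontinuity of Lelong numbers, $L^nS\not\to CT$, so $Z$ is attracting. It follows that $\mathcal E_f$ consists of the minimal sets satisfying (1.1).

Finally, let such a $Z$ have codimension $p$, and let $e$ be the local degree of $f^s$ at a general point of $Z$. The local degree of a finite holomorphic map is at least the product of the vanishing orders of its coordinates. So (1.1) gives $e^j\ge(\delta\lambda^{sj})^p$ for all $j$, and hence $e\ge\lambda^{sp}$. The restriction $f^s|_Z$ has degree $\lambda^{s(k-p)}$. The preimages in $Z$ of a general point of $Z$ therefore account for the whole degree $\lambda^{sk}$. Since $f^s$ is finite and open, every component of $f^{-s}(Z)$ maps onto $Z$. Thus $f^{-s}(Z)=Z$. ∎
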